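\documentclass[11pt,reqno]{amsart}
\usepackage[letterpaper,margin=1.05in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,mathtools,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ddc}{i\partial\bar\partial}
\newcommand{\F}{\mathcal F}
\newcommand{\N}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Amp}{Amp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ric}{Ric}
\title[Regularity in big cohomology classes]
{$C^{2,\alpha}$ Estimates and Smoothness for Complex\\ Monge--Amp\`ere Equations in Big Cohomology Classes}
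\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
In every big cohomology class of a compact K\"ahler manifold, nef or not, the solution of the complex Monge--Amp\`ere equation with a positive $C^\alpha$ density is $C^{2,\alpha}$ on the ample locus. It is smooth there if the density is smooth. This settles the regularity problem of Boucksom--Eyssidieux--Guedj--Zeriahi. The same method continues the K\"ahler--Ricci flow, smoothly on the ample locus, for as long as its class remains big.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
We work on a connected compact K\"ahler manifold $(M,\chi)$ with $\dim_{\mathbb C}M=n\ge2$. Fix a smooth closed real $(1,1)$-form $\theta$ whose class is \emph{big}: it contains a K\"ahler current, that is, a closed current dominating a positive multiple of $\chi$. The \emph{ample locus} $\Amp[\theta]$ is the Zariski open set of points near which some K\"ahler current in $[\theta]$ with analytic singularities is smooth. Write $\theta_u=\theta+\ddc u$. Our subject is the equation
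\begin{equation}\label{eq:main}
 \langle\theta_u^n\rangle=e^{\lambda u+G}\chi^n,\qquad
 \theta_u\ge0,\qquad
 \int_M\langle\theta_u^n\rangle=\vol[\theta],\qquad G\in C^\alpha(M),
\end{equation}
where $\lambda\in\mathbb R$ and the brackets denote the non-pluripolar product.

In a K\"ahler class, Yau \cite{Yau} solved \eqref{eq:main} smoothly for smooth $G$ and $\lambda\ge0$; the case $\lambda>0$ is also due to Aubin \cite{Aubin}. The theory for H\"older densities is recent. Li--Wang--Zheng \cite{LWZ} proved the global $C^{2,\alpha}$ estimate, and Xu \cite{Xu} extended it to the complex $k$-Hessian equations. See \cite{Herm} for Hermitian manifolds and Huang--Zhang \cite{HZ} for the Dirichlet problem. These works start from a smooth, strictly admissible background. A big class which is not K\"ahler contains no smooth positive form.

For big classes, Boucksom--Eyssidieux--Guedj--Zeriahi \cite{BEGZ} proved existence and uniqueness of weak solutions when $\lambda\ge0$. (For $\lambda=0$ one assumes $\int_Me^G\chi^n=\vol[\theta]$ and normalizes $u$.) Darvas--Zhang \cite{DZ} obtained solutions for $\lambda<0$ under a stability condition. When $G$ is smooth and the class is also \emph{nef}, the solution is smooth on the ample locus by \cite[Theorem C]{BEGZ}, which followed work of Tsuji \cite{Tsuji} and Eyssidieux--Guedj--Zeriahi \cite{EGZ09}. The authors of \cite{BEGZ} left open whether nefness can be dropped; see also the problem list \cite{DGZ}.

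The difficulty is that a class which is not nef is not a limit of K\"ahler classes, so there are no evident smooth solutions to estimate. One cannot reduce to the nef case by blowing up, since Zariski decompositions need not exist on any modification \cite{Nakayama}. The best general result known to us is H\"older continuity of $u$ on the ample locus \cite{DDGHKZ}. The interior regularity theorems of \cite{LLZ,DHHLSZ} require a H\"older continuous gradient, and the interior estimates of \cite{CHS,HS} require convexity or growth conditions on the solution. For envelopes in big classes, a Laplacian bound was studied by Berman--Demailly \cite{BD} and established by Di Nezza--Trapani \cite{DT}.

We remove the nefness assumption, and we allow H\"older densities at the same time. Let $d$ be the minimum of $1$ and the distance to $M\setminus\Amp[\theta]$.

\begin{theorem}\label{thm:main}
Let $[\theta]$ be big, $\lambda\in\mathbb R$ and $0<\alpha<1$. Every solution $u$ of \eqref{eq:main} belongs to $C^{2,\alpha}_{\rm loc}(\Amp[\theta])$, and there are constants $C,N$ such that
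\begin{equation}\label{eq:target}
 C^{-1}d^N\chi\le\theta_u\le Cd^{-N}\chi\qquad\text{on }\Amp[\theta].
\end{equation}
If $G$ is smooth, then $u$ is smooth on $\Amp[\theta]$. If $\lambda=0$ and $\sup_Mu=0$, then for every $U\Subset\Amp[\theta]$,
\[
 \|u\|_{C^{2,\alpha}(U)}\le C(M,\chi,\theta,\alpha,U,\|G\|_{C^\alpha(M)}).
\]
\end{theorem}

For a K\"ahler class this is the theorem of Li--Wang--Zheng, which our proof does not use. For smooth $G$ it extends the Calabi--Yau theorem to the whole big cone.

\begin{corollary}\label{cor:calabi}
Let $R$ be a smooth closed real $(1,1)$-form cohomologous to $\Ric(\chi)$. Every big class contains a positive current with minimal singularities which, on the ample locus, is a smooth K\"ahler metric with Ricci form $R$.
\end{corollary}

We deduce Theorem~\ref{thm:main} from a statement in which the density may have zeros and poles. Such densities arise on resolutions of singular varieties and for twisted K\"ahler--Einstein metrics.

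\begin{theorem}\label{thm:general}
Let $\theta_\psi$ be a K\"ahler current with analytic singularities, with $\psi\le0$, and let $\Omega=\{\psi>-\infty\}$. Let $G\in C^\alpha(M)$, and let $\varphi^\pm$ be $B_0\chi$-psh functions with $\sup_M\varphi^\pm=0$. Suppose that $u$ is $\theta$-psh and
\begin{equation}\label{eq:general}
 \langle\theta_u^n\rangle=e^{G+\varphi^+-\varphi^-}\chi^n,\qquad
 \int_M\langle\theta_u^n\rangle=\vol[\theta],\qquad \psi-C_0\le u\le0.
\end{equation}
Then, on every open set $U\subset\Omega$ on which $\varphi^-$ is locally bounded,
\begin{equation}\label{eq:general-bound}
 0\le\theta_u\le Ce^{-A(\psi+\varphi^-)}\chi.
\end{equation}
The constants $A,C$ depend only on $M,\chi,\theta,\psi,\alpha,B_0,C_0$ and $\|G\|_{C^\alpha(M)}$. If moreover $G+\varphi^+-\varphi^-\in C^{m,\alpha}_{\rm loc}(U)$ for an integer $m\ge0$, then $u\in C^{m+2,\alpha}_{\rm loc}(U)$.
\end{theorem}

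The lower bound for $u$ in \eqref{eq:general} is automatic when the density lies in $L^p$ for some $p>1$.

There is a parallel problem for the K\"ahler--Ricci flow. Song--Tian \cite{ST} continued the flow through divisorial contractions and flips of projective varieties. T\^o \cite{To} and Dang \cite{Dang} constructed viscosity and pluripotential flows in big classes. Our method gives a flow which is smooth on the ample locus, on any compact K\"ahler manifold and without the minimal model program.

\begin{theorem}\label{thm:flow}
Put $\theta_t=\chi-t\Ric(\chi)$ and $T=\sup\{t>0:[\theta_t]\text{ is big}\}$. There are $\theta_t$-psh functions $u(t)$ with minimal singularities, $0\le t<T$, with the following property. For every $0<S<T$, the function $u$ is smooth on $\Amp[\theta_S]\times[0,S]$, and there the forms $\omega(t)=\theta_t+\ddc u(t)$ are K\"ahler metrics satisfying
\[
 \partial_t\omega=-\Ric(\omega),\qquad\omega(0)=\chi.
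\]
The function $u$ is the largest subsolution in the sense of Definition~\ref{def:sub}. It agrees with the potential of the classical flow while that flow exists.
\end{theorem}

The argument has three steps.
\begin{enumerate}[leftmargin=*,itemsep=4pt]
\item We give up closedness. Let $Z=M\setminus\Omega$, and replace $\theta$ by $\Theta_\ell=\theta+f_\ell\chi$, where $f_\ell\ge0$ is uniformly bounded and supported within distance $2\cdot4^{-\ell}$ of $Z$. This form is $\ddc$-equivalent to a Hermitian metric, so Cherrier's theorem gives smooth solutions $v_\ell$ on all of $M$. The volume condition in \eqref{eq:general} forces $v_\ell\to u$.

\item The derivatives of $\Theta_\ell$ are unbounded as $\ell\to\infty$, but they grow only like a power of the distance to $Z$. In the Aubin--Yau inequality they appear divided by the trace of the unknown metric. With the weight of Tsuji \cite{Tsuji}, the only points that matter are those where the trace exceeds a much larger power, and there these terms are harmless. We absorb the torsion by a convex correction, as in Phong--Sturm \cite{PS} and Tosatti--Weinkove \cite{TW}, and we treat $\varphi^-$ as in P\u aun \cite{Paun}. Guedj--Lu \cite{GL} combined these devices for a fixed semipositive form on a Hermitian manifold.

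\item To use only $\|G\|_{C^\alpha}$, we start from the dyadic comparison in \cite[Section 8]{Xu}. There the maximal trace along a flow at time $t$ is compared with that at time $2t$, using strict concavity of the operator. We give a weighted elliptic version, based on equations with a large zeroth order coefficient like those of Berman \cite{Berman}. Running the induction from fine scales to coarse ones avoids preliminary gradient, Sobolev and $W^{2,p}$ estimates.
\end{enumerate}

We treat only the Monge--Amp\`ere operator. Step (2) uses the Aubin--Yau inequality, and we make no claim about $k$-Hessian equations with $k<n$.

Section~\ref{sec:prelim} states the results we quote. Sections~\ref{sec:ineq} and~\ref{sec:trace} prove the weighted trace estimate, and Section~\ref{sec:approx} constructs the approximations. Theorems~\ref{thm:main} and~\ref{thm:general} are proved in Section~\ref{sec:proof}, and Theorem~\ref{thm:flow} in Section~\ref{sec:flow}.

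\section{Preliminaries}\label{sec:prelim}

\subsection{Notations}
Norms, covariant derivatives and $L^p$ spaces refer to $\chi$, and $\Delta=\tr_\chi\ddc$. For a Hermitian metric $\omega=ig_{j\bar k}\,dz^j\wedge d\bar z^k$, put
\[
 \tau=\tr_\chi\omega,\qquad \F=\tr_\omega\chi,\qquad
 Lw=g^{j\bar k}w_{j\bar k},\qquad \Gamma(w)=g^{j\bar k}w_jw_{\bar k}.
\]
If $\omega^n=e^H\chi^n$ and $\xi$ is a semipositive $(1,1)$-form, diagonalizing $\omega$ gives
\begin{equation}\label{eq:algebra}
 ne^{H/n}\le\tau\le e^H\F^{n-1},\qquad
 ne^{-H/n}\le\F,\qquad \tr_\chi\xi\le\tau\tr_\omega\xi.
\end{equation}
For a smooth real $(1,1)$-form $\Theta$ we use the pointwise quantity
\[
 \N(\Theta)=|\Theta|+|\nabla\Theta|+|\nabla^2\Theta|.
\]

\subsection{Big classes}
Let $\theta_\psi$ be a K\"ahler current with analytic singularities. This means that $\psi$ is smooth outside a proper analytic set $Z$, and that locally it differs by a bounded function from a positive multiple of $\log\sum|F_i|^2$, where the holomorphic functions $F_i$ define $Z$. By Demailly \cite{Demailly} and Boucksom \cite[Theorem 3.17]{Boucksom}, every big class contains such a current with $M\setminus Z=\Amp[\theta]$.

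Put $\Omega=M\setminus Z$ and $d=\min\{1,\operatorname{dist}(\cdot,Z)\}$, with $d=1$ if $Z$ is empty. After subtracting a constant from $\psi$, there are $a\in(0,1]$ and $c,C>0$ such that
\begin{equation}\label{eq:psi}
 \theta_\psi\ge a\chi,\qquad C(\log d-1)\le\psi\le c\log d\le0.
\end{equation}
The lower bound for $\psi$ is the \L ojasiewicz inequality.

If a $\theta$-psh function $w$ is locally bounded on $\Omega$, then $\langle\theta_w^n\rangle$ is the Bedford--Taylor measure on $\Omega$, extended by zero. By \cite[Section 1]{BEGZ},
\begin{equation}\label{eq:volume}
 \int_\Omega\theta_w^n\le\vol[\theta].
\end{equation}
Let $V_\theta$ be the supremum of all nonpositive $\theta$-psh functions. One says that $w$ has \emph{minimal singularities} if $w\ge V_\theta-C$.

\begin{proposition}[{\cite[Theorems A, B and 4.1]{BEGZ}}]\label{prop:begz}
Let $h\ge0$ lie in $L^p$, $p>1$, with $\int_Mh\chi^n=\vol[\theta]$. There is a unique $\theta$-psh function $w$ with $\langle\theta_w^n\rangle=h\chi^n$ and $\sup_Mw=0$. It satisfies $w\ge V_\theta-C$, where $C$ depends only on $M,\chi,\theta,p$ and a bound for $\|h\|_{L^p}$.
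\end{proposition}

For $\theta=\chi$ we have $V_\theta=0$, and this is Ko\l odziej's estimate \cite{Kol}.

\subsection{Weak solutions}
In the next three statements the functions are defined on a ball in $\mathbb C^n$, and $\det(w_{j\bar k})$ is understood in the sense of Bedford--Taylor \cite{BT}. We apply them after adding a local potential of $\theta$.

\begin{proposition}[{\cite[Proposition 1.3]{EGZ11}}]\label{prop:viscosity}
Let $w$ be bounded and psh, with $\det(w_{j\bar k})\ge g$ for a continuous $g\ge0$. If $v$ is smooth and $w-v$ has a local maximum at $x$, then $(v_{j\bar k})\ge0$ and $\det(v_{j\bar k})\ge g$ at $x$.
\end{proposition}

\begin{proposition}[{\cite{DZZ,Wang}; see also \cite{LLZ}}]\label{prop:local}
Let $w$ be bounded and psh, with bounded Laplacian and $\det(w_{j\bar k})=e^H$, $H\in C^\alpha$. Then $w\in C^{2,\alpha}_{\rm loc}$. The interior bounds depend only on $n$, $\alpha$, the domains, $\|H\|_{C^\alpha}$ and the bounds for $w$ and its Laplacian.
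\end{proposition}

If $H\in C^{m,\alpha}$, linear Schauder theory then gives $w\in C^{m+2,\alpha}_{\rm loc}$. We also need the following standard closure property.

\begin{lemma}\label{lem:closure}
Let $w_\ell$ be smooth psh functions converging in $L^1_{\rm loc}$ to a locally bounded psh function $w$. If $g_\ell=\det((w_\ell)_{j\bar k})$ converges to $g$ almost everywhere, then $\det(w_{j\bar k})\ge g$.
\end{lemma}
\begin{proof}
Let $\zeta_r$ be a radial mollifier. Concavity of $\det^{1/n}$ gives
\[
 \det\bigl((w_\ell*\zeta_r)_{j\bar k}\bigr)^{1/n}\ge g_\ell^{1/n}*\zeta_r.
\]
By Fatou's lemma, $g^{1/n}$ is locally integrable and $\det((w*\zeta_r)_{j\bar k})\ge(g^{1/n}*\zeta_r)^n$. As $r\downarrow0$, the functions $w*\zeta_r$ decrease to $w$, so the left side converges weakly to $\det(w_{j\bar k})$ by \cite{BT}. The right side converges to $g$ almost everywhere. A second use of Fatou's lemma proves the claim.
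\end{proof}

\subsection{Smooth solutions and regularization}
\begin{proposition}[Cherrier \cite{Cherrier}]\label{prop:cherrier}
Let $\omega$ be a Hermitian metric on $M$, let $F$ be smooth, and let $\beta>0$. There is a smooth function $w$ with
\[
 \omega+\ddc w>0,\qquad(\omega+\ddc w)^n=e^{\beta w+F}\omega^n.
\]
\end{proposition}

Every $B\chi$-psh function, $B>0$, is a decreasing limit of smooth $B\chi$-psh functions \cite{Demailly,BK}. For H\"older functions we use the heat semigroup $P_t=e^{t\Delta}$. It satisfies the standard bounds (see \cite[Lemma 2.3]{Xu})
\begin{equation}\label{eq:heat}
 \|P_tG-G\|_\infty+t\|\Delta P_tG\|_\infty\le C_*\|G\|_{C^\alpha(M)}\,t^{\alpha/2},\qquad0<t\le1,
\end{equation}
with $C_*=C_*(M,\chi,\alpha)$.

\section{Differential inequalities for a non-closed background}\label{sec:ineq}
In this section $\Theta$ is any smooth real $(1,1)$-form, $v$ is smooth, and
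\[
 \omega=\Theta+\ddc v>0,\qquad\omega^n=e^H\chi^n,\qquad\N=\N(\Theta).
\]
We repeat the Aubin--Yau computation because we need its pointwise dependence on $\Theta$.

\begin{lemma}\label{lem:aubin-yau}
There is $C=C(M,\chi)$ such that
\begin{equation}\label{eq:aubin-yau}
 L\log\tau\ge\frac{\Delta H}{\tau}-C\Bigl(1+\frac{\N}{\tau}\Bigr)\F
 -C\frac{\N}{\tau}\sqrt{\F\,\Gamma(\log\tau)}.
\end{equation}
\end{lemma}
\begin{proof}
Take K\"ahler normal coordinates for $\chi$ in which $(g_{j\bar k})$ is diagonal at the given point. Since $\omega-\Theta=\ddc v$, at that point
\begin{equation}\label{eq:commute}
 |\partial_jg_{p\bar p}-\partial_pg_{j\bar p}|\le C\N,\qquad
 |\partial_j\partial_{\bar j}g_{p\bar p}-\partial_p\partial_{\bar p}g_{j\bar j}|\le C\N.
\end{equation}
Differentiating $\tau=\chi^{p\bar q}g_{p\bar q}$ and $H=\log\det g-\log\det\chi$ twice gives
\begin{align*}
 L\tau&\ge\sum_{j,p}g^{j\bar j}\partial_j\partial_{\bar j}g_{p\bar p}-C\tau\F,\\
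 \Delta H&\le\sum_{j,p}g^{j\bar j}\partial_p\partial_{\bar p}g_{j\bar j}
 -\sum_{j,k,p}g^{j\bar j}g^{k\bar k}|\partial_pg_{j\bar k}|^2+C.
\end{align*}
Keep only the terms with $k=p$, and use \eqref{eq:commute} and $\tau\F\ge n^2$. Then
\begin{equation}\label{eq:Ltau}
 L\tau\ge\Delta H+E-C(\tau+\N)\F,\qquad
 E=\sum_{j,p}g^{j\bar j}g^{p\bar p}|\partial_pg_{j\bar p}|^2.
\end{equation}
By \eqref{eq:commute}, $\sum_p\partial_pg_{j\bar p}=\tau_j-T_j$ with $|T_j|\le C\N$. The Cauchy--Schwarz inequality, used twice, yields
\[
 \tau E\ge\sum_jg^{j\bar j}|\tau_j-T_j|^2\ge\Gamma(\tau)-C\N\sqrt{\F\,\Gamma(\tau)}.
\]
Insert this and \eqref{eq:Ltau} into $L\log\tau=L\tau/\tau-\Gamma(\tau)/\tau^2$.
\end{proof}

Define
\[
 \Phi(s)=s-e^{-s},\qquad s\ge0.
\]
Then $s-1\le\Phi(s)\le s$, $1\le\Phi'\le2$ and $\Phi''=-e^{-s}$.

\begin{lemma}\label{lem:max}
There is $C_1=C_1(M,\chi)$ with the following property. Let $\sigma\ge0$ be smooth near $x$, and suppose that $Q=\log\tau-\Phi(\sigma)$ has a local maximum at $x$. If $Q\ge1$ and $\N^2\le e^\sigma$ at $x$, then at $x$ we have $\tau\ge1$ and
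\begin{equation}\label{eq:max}
 \Phi'(\sigma)L\sigma\ge\frac{\Delta H}{\tau}-C_1\F.
\end{equation}
\end{lemma}
\begin{proof}
From $Q\ge1$ we get $\tau\ge e^\sigma\ge1$, and hence $\N/\tau\le e^{-\sigma/2}\le1$. From $dQ=0$ we get $\Gamma(\log\tau)\le4\Gamma(\sigma)$. Thus \eqref{eq:aubin-yau} gives
\[
 L\log\tau\ge\frac{\Delta H}{\tau}-2C\F-2C\sqrt{\F e^{-\sigma}\Gamma(\sigma)}
 \ge\frac{\Delta H}{\tau}-(2C+C^2)\F-e^{-\sigma}\Gamma(\sigma).
\]
Combine this with $0\ge LQ=L\log\tau-\Phi'(\sigma)L\sigma+e^{-\sigma}\Gamma(\sigma)$.
\end{proof}

\section{A weighted bound for \texorpdfstring{$\tr_\chi\omega$}{the trace}}\label{sec:trace}

\begin{proposition}[Weighted trace bound]\label{prop:trace}
Let $\Theta$ be a smooth real $(1,1)$-form, and let $v,G,p,q\in C^\infty(M)$ satisfy
\[
 \omega=\Theta+\ddc v>0,\qquad\omega^n=e^{G+p-q}\chi^n.
\]
Let $Z$ be a proper analytic subset, and let $\Psi$ be smooth on $\Omega=M\setminus Z$ and tend to $-\infty$ at $Z$. Put $\rho=v-\Psi$. Suppose that, for constants $\delta,B>0$ and a smooth form $\xi\ge0$,
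\begin{enumerate}[label=\textup{(\arabic*)}]
\item $\|G\|_{C^\alpha(M)}\le B$, $p\le B$, $\Delta p\ge-B$ and $\ddc q\le\xi$;
\item $\Theta+\ddc\Psi\ge\delta(\chi+\xi)$ on $\Omega$;
\item $\rho\ge1$, $\N(\Theta)^2\le e^{B\rho}$ and $-q\le B\rho$ on $\Omega$.
\end{enumerate}
Then $\tr_\chi\omega\le Ce^{A\rho}$ on $\Omega$, where $A$ and $C$ depend only on $M,\chi,\alpha,\delta,B$.
\end{proposition}

We keep these hypotheses for the rest of the section, and all constants have the stated dependence. Fix
\[
 A=\max\{B+1,(C_1+1)/\delta\}.
\]

\subsection{The auxiliary equations}
For integers $j\ge0$, put $G_j=P_{4^{-j}}G$ and $\eps_j=C_*B\,2^{-j\alpha}$. In this section the subscript $j$ never denotes a derivative. By \eqref{eq:heat},
\[
 |G_j-G|\le\eps_j,\qquad|\Delta G_j|\le4^j\eps_j,\qquad\eps_{j}\le2\eps_{j+1}.
\]
Proposition~\ref{prop:cherrier} gives smooth functions $v_j$ with
\begin{equation}\label{eq:aux}
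 \omega_j=\Theta+\ddc v_j>0,\qquad
 \omega_j^n=e^{4^j(v_j-v)+G_j-G}\,\omega^n.
\end{equation}
Let $\tau_j,\F_j,L_j$ be the quantities attached to $\omega_j$, and let $\tau=\tr_\chi\omega$. Define
\[
 Y_j=\log\tau_j-\Phi(A\rho),\qquad m_j=\sup_\Omega Y_j,\qquad
 m=\sup_\Omega\bigl(\log\tau-\Phi(A\rho)\bigr).
\]
These suprema are finite, since $\tau_j$ and $\tau$ are smooth on $M$. Our task is to bound $m$.

\begin{lemma}\label{lem:aux}
We have
\begin{equation}\label{eq:aux-bounds}
 |v_j-v|\le4^{-j}\eps_j,\qquad\Bigl|\log\frac{\omega_j^n}{\omega^n}\Bigr|\le2\eps_j,\qquad
 \liminf_{j\to\infty}m_j\ge m.
\end{equation}
\end{lemma}
\begin{proof}
At a maximum of $v_j-v$ we have $\omega_j\le\omega$, so $4^j(v_j-v)\le G-G_j\le\eps_j$. The minimum is treated in the same way. The second bound then follows from \eqref{eq:aux}. Finally, $\tau_j-\tau=\Delta(v_j-v)$ tends to zero as a distribution. Passing to the limit in $\tau_j\le e^{m_j}e^{\Phi(A\rho)}$ on $\Omega$ proves the last assertion.
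\end{proof}

\subsection{Comparison of consecutive scales}
Put $C_2=e^2+1+B+An$.

\begin{lemma}\label{lem:point}
Let $j\ge1$ and $K\ge0$. Suppose that $m\ge3$, $m_j\ge m-1$, and $\kappa:=(A+9K)\eps_j\le1/4$. Then there is a point of $\Omega$ at which
\begin{equation}\label{eq:point}
 Y_j\ge m_j-4\kappa,\qquad
 \F_j+K4^j\bigl(\tr_{\omega_j}\omega_{j-1}-n\bigr)\le C_24^j.
\end{equation}
\end{lemma}
\begin{proof}
Set
\[
 \sigma=A(v_j-\Psi)+K4^j(v_j-v_{j-1}),\qquad Q=\log\tau_j-\Phi(\sigma).
\]
By \eqref{eq:aux-bounds}, $4^j|v_j-v_{j-1}|\le\eps_j+4\eps_{j-1}\le9\eps_j$. Hence $|\sigma-A\rho|\le\kappa$. Since $\rho\ge1$ and $A\ge B+1$, it follows that
\[
 \sigma\ge B\rho,\qquad\N(\Theta)^2\le e^\sigma,\qquad|Q-Y_j|\le2\kappa.
\]
The function $Q$ tends to $-\infty$ at $Z$, so it attains its maximum at some $x\in\Omega$. We compute at $x$. There
\[
 Q\ge m_j-2\kappa\ge1,\qquad Y_j\ge m_j-4\kappa\ge m-2.
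\]
The last inequality and the definition of $m$ give $\tau\le e^2\tau_j$. Lemma~\ref{lem:max} applies to $\omega_j$, with
\[
 H_j=4^j(v_j-v)+G_j+p-q.
\]
Using $\tau_j\ge1$, $\eps_j\le1$, hypothesis (1) and \eqref{eq:algebra}, we find
\[
 \frac{\Delta H_j}{\tau_j}
 \ge\frac{4^j(\tau_j-\tau)-4^j\eps_j-B-\tr_\chi\xi}{\tau_j}
 \ge-(e^2+1+B)4^j-\tr_{\omega_j}\xi.
\]
This lower bound is negative and $\Phi'\ge1$. So \eqref{eq:max} implies
\[
 L_j\sigma\ge-(e^2+1+B)4^j-\tr_{\omega_j}\xi-C_1\F_j.
\]
On the other hand, hypothesis (2) gives
\[
 L_j\sigma\le An-A\delta\bigl(\F_j+\tr_{\omega_j}\xi\bigr)-K4^j\bigl(\tr_{\omega_j}\omega_{j-1}-n\bigr).
\]
Since $A\delta\ge C_1+1$, these two inequalities prove \eqref{eq:point}.
\end{proof}

Put $\eta_j=\eps_j^{1/3}$ and $C_3=4(A+36C_2)+1$. The sequence $\eta_j$ decays geometrically, so we can fix $j_0\ge1$ with
\begin{equation}\label{eq:j0}
 \eta_{j_0}\le\frac1{72},\qquad C_3\sum_{j\ge j_0}\eta_j\le\frac12.
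\end{equation}

\begin{lemma}\label{lem:step}
If $m\ge3$, $j>j_0$ and $m_j\ge m-1$, then $m_{j-1}\ge m_j-C_3\eta_j$.
\end{lemma}
\begin{proof}
Write $\eta=\eta_j$ and take $K=4C_2\eta^{-2}$. Then $\kappa\le(A+36C_2)\eta\le1/4$ by \eqref{eq:j0}. Let $x$ be the point given by Lemma~\ref{lem:point}. We claim that
\begin{equation}\label{eq:claim}
 \tau_{j-1}(x)>e^{-\eta}\tau_j(x).
\end{equation}
Let $\mu_1\le\dots\le\mu_n$ be the eigenvalues of $\omega_{j-1}$ with respect to $\omega_j$ at $x$. By \eqref{eq:aux-bounds}, $\sum_i\log\mu_i\ge-6\eps_j=-6\eta^3$. If \eqref{eq:claim} fails, then $\mu_1\le e^{-\eta}$, because $\tau_{j-1}\ge\mu_1\tau_j$. The function $\mu-1-\log\mu$ is nonnegative, and it decreases on $(0,1]$. Therefore
\begin{align*}
 \tr_{\omega_j}\omega_{j-1}-n
 &=\sum_i(\mu_i-1-\log\mu_i)+\sum_i\log\mu_i\\
 &\ge e^{-\eta}-1+\eta-6\eta^3\ge\frac{\eta^2}3-6\eta^3\ge\frac{\eta^2}4.
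\end{align*}
Now \eqref{eq:point} gives $\F_j(x)\le0$, which is impossible. This proves \eqref{eq:claim}. Consequently
\[
 m_{j-1}\ge Y_{j-1}(x)\ge Y_j(x)-\eta\ge m_j-4\kappa-\eta\ge m_j-C_3\eta.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:trace}]
We may assume $m\ge3$. By Lemma~\ref{lem:aux}, there is $J>j_0$ with $m_J\ge m-1/2$. No bound for $J$ is needed. Lemma~\ref{lem:step} and \eqref{eq:j0} give, by downward induction,
\[
 m_j\ge m_J-C_3\sum_{i=j+1}^J\eta_i\ge m-1,\qquad j_0\le j\le J.
\]
Apply Lemma~\ref{lem:point} with $j=j_0$ and $K=0$. At the resulting point, $Y_{j_0}\ge m-2$ and $\F_{j_0}\le C_24^{j_0}$. Also $H_{j_0}\le C+B\rho$, by \eqref{eq:aux-bounds} and hypotheses (1) and (3). So \eqref{eq:algebra} gives $\log\tau_{j_0}\le C+B\rho$ at this point. Thus
\[
 m-2\le C+B\rho-\Phi(A\rho)\le C+1.
\]
Since $\tau\le e^{m+\Phi(A\rho)}\le e^me^{A\rho}$, the proposition follows.
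\end{proof}

\section{Approximation by Hermitian metrics}\label{sec:approx}

\subsection{The background forms}
\begin{lemma}\label{lem:background}
Let $\psi$ satisfy \eqref{eq:psi}. There are constants $b,C$ and smooth functions $f_\ell,\psi_\ell$ on $M$, $\ell\ge1$, such that the forms $\Theta_\ell=\theta+f_\ell\chi$ satisfy
\begin{gather*}
 0\le f_\ell\le b,\qquad f_\ell=0\ \text{ on }\{d\ge2\cdot4^{-\ell}\},\qquad
 \Theta_\ell+\ddc\psi_\ell>0\ \text{ on }M,\\
 \N(\Theta_\ell)\le Ce^{-2\psi/c}\ \text{ on }\Omega.
\end{gather*}
\end{lemma}
\begin{proof}
Choose $b>0$ with $\theta+b\chi>0$. Let $0\le f_\ell\le b$ be a cutoff equal to $b$ on $\{d\le4^{-\ell}\}$ and to $0$ on $\{d\ge2\cdot4^{-\ell}\}$, with $|\nabla f_\ell|\le C4^\ell$ and $|\nabla^2f_\ell|\le C16^\ell$. To construct it, mollify $b$ times the indicator of $\{d<\frac32\,4^{-\ell}\}$ in finitely many charts, at a small fixed multiple of the scale $4^{-\ell}$, and patch with a fixed partition of unity. Then $\N(\Theta_\ell)\le Cd^{-2}\le Ce^{-2\psi/c}$.

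Let $\zeta$ be smooth and convex on $\mathbb R$, constant on $(-\infty,-1]$, with $\zeta(s)=s$ for $s\ge0$. Choose $N_\ell$ such that $\psi>-N_\ell$ on $\{d\ge4^{-\ell}\}$, and put $\psi_\ell=\zeta(\psi+N_\ell)$. This function is constant near $Z$, so it is smooth on $M$. On $\{d\ge4^{-\ell}\}$ we have $\Theta_\ell+\ddc\psi_\ell\ge\theta_\psi>0$. Elsewhere $f_\ell=b$, and since $0\le\zeta'\le1$,
\[
 \Theta_\ell+\ddc\psi_\ell\ge\zeta'\theta_\psi+(1-\zeta')(\theta+b\chi)>0.\qedhere
\]
\end{proof}

\subsection{The approximate solutions}
For the rest of this section assume the hypotheses of Theorem~\ref{thm:general}, and put $h=e^{G+\varphi^+-\varphi^-}$. Subtract a constant from $\psi$ so that \eqref{eq:psi} holds and $\psi\le u\le0$. Increase $B_0$ so that $\theta\le B_0\chi$.

Choose smooth $B_0\chi$-psh functions $u_\ell\downarrow u$ and $\varphi^\pm_\ell\downarrow\varphi^\pm$, all bounded above by $1$. Choose smooth $G_\ell\le G$ converging uniformly to $G$, with $\|G_\ell\|_{C^\alpha}\le C\|G\|_{C^\alpha}$. Set
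\[
 h_\ell=e^{G_\ell+\varphi_\ell^+-\varphi_\ell^-}.
\]
Almost everywhere, $h_\ell\to h$ and
\[
 (h_\ell-h)_+\le e^{G-\varphi^-_\ell}\bigl(e^{\varphi_\ell^+}-e^{\varphi^+}\bigr).
\]
The first factor is bounded for each $\ell$, and the second tends to zero in $L^2$. We replace the sequence $\varphi_\ell^+$ alone by a sufficiently fast subsequence, and thereby arrange that
\begin{equation}\label{eq:excess}
 s_\ell:=\|(h_\ell-h)_+\|_{L^2}+\ell^{-1}\longrightarrow0.
\end{equation}
Proposition~\ref{prop:cherrier}, applied to the Hermitian metric $\Theta_\ell+\ddc\psi_\ell$, gives $v_\ell\in C^\infty(M)$ with
\begin{equation}\label{eq:approx}
 \Theta_\ell+\ddc v_\ell>0,\qquad
 (\Theta_\ell+\ddc v_\ell)^n=e^{v_\ell-u_\ell}h_\ell\,\chi^n.
\end{equation}
The subsolution in the next proof is of the kind used for stability estimates in \cite{GLZ}.

\begin{lemma}[Potential bounds]\label{lem:C0}
There are numbers $\gamma_\ell>0$ tending to zero such that, for large $\ell$,
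\begin{equation}\label{eq:C0}
 (1-\gamma_\ell)u+\gamma_\ell\psi-C\gamma_\ell\le v_\ell\le C.
\end{equation}
In particular, $v_\ell\ge\psi-1$ for large $\ell$.
\end{lemma}
\begin{proof}
The integral of $\tr_\chi(\Theta_\ell+\ddc v_\ell)$ equals that of $\tr_\chi\Theta_\ell$, so it is bounded. By \eqref{eq:algebra} and Jensen's inequality,
\[
 \int_M(v_\ell-u_\ell+\log h_\ell)\,\chi^n\le C.
\]
Here $-u_\ell+\log h_\ell\ge\varphi^+-C$, and $\|\varphi^+\|_{L^1}\le C$ because $\sup_M\varphi^+=0$. Hence $\int_Mv_\ell\chi^n\le C$. Since $\Delta v_\ell\ge-C$, Green's formula gives $v_\ell\le C$.

For the lower bound, put $g_\ell=1+(h_\ell-h)_+/s_\ell$. These functions are bounded in $L^2$. Proposition~\ref{prop:begz}, applied to the class $[\chi]$, gives $\chi$-psh functions $w_\ell$ with
\[
 -C\le w_\ell\le0,\qquad(\chi+\ddc w_\ell)^n\ge c_0g_\ell\chi^n,
\]
where $c_0>0$ is independent of $\ell$. Let $\gamma=\gamma_\ell=a^{-1}(s_\ell/c_0)^{1/n}$, and take $\ell$ so large that $\gamma\le1/2$. Define
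\[
 \underline v=(1-\gamma)u+\gamma(\psi+aw_\ell).
\]
Then $\underline v\le u\le u_\ell$, and
\[
 \theta_{\underline v}=(1-\gamma)\theta_u+\gamma a(\chi+\ddc w_\ell)+\gamma(\theta_\psi-a\chi).
\]
The three terms are closed positive currents with locally bounded potentials on $\Omega$. Expanding the product, we obtain on $\Omega$
\[
 \theta_{\underline v}^n\ge\bigl[(1-\gamma)^nh+(h_\ell-h)_+\bigr]\chi^n\ge(1-\gamma)^nh_\ell\,\chi^n.
\]

The function $\underline v-v_\ell$ is upper semicontinuous and tends to $-\infty$ at $Z$. It therefore has a maximum point $x\in\Omega$. By Proposition~\ref{prop:viscosity}, at $x$ we have $\theta_{v_\ell}\ge0$ and $\theta_{v_\ell}^n\ge(1-\gamma)^nh_\ell\chi^n$. Since $f_\ell\ge0$, equation \eqref{eq:approx} gives $v_\ell(x)-u_\ell(x)\ge n\log(1-\gamma)$. Thus
\[
 \sup_M(\underline v-v_\ell)\le u_\ell(x)-v_\ell(x)\le-n\log(1-\gamma)\le2n\gamma,
\]
which proves \eqref{eq:C0}.
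\end{proof}

\begin{proposition}[Convergence]\label{prop:convergence}
A subsequence of $v_\ell$ converges to $u$ in $L^1(M)$.
\end{proposition}
\begin{proof}
The functions $v_\ell$ are $(B_0+b)\chi$-psh, and they are bounded in $L^1$ by Lemma~\ref{lem:C0}. A subsequence converges in $L^1$ and almost everywhere to a quasi-psh function $v$. Since $f_\ell\to0$ in $L^1$, the limit is $\theta$-psh on all of $M$. By \eqref{eq:C0}, $v\ge u$ almost everywhere, and hence everywhere. In particular $v$ is locally bounded on $\Omega$.

On each compact subset of $\Omega$ we have $\Theta_\ell=\theta$ for large $\ell$. Lemma~\ref{lem:closure} and \eqref{eq:approx} give $\theta_v^n\ge e^{v-u}h\chi^n$ on $\Omega$. By \eqref{eq:volume} and \eqref{eq:general},
\[
 \vol[\theta]\ge\int_\Omega\theta_v^n\ge\int_\Omega e^{v-u}h\,\chi^n\ge\int_\Omega h\,\chi^n=\vol[\theta].
\]
As $h>0$ almost everywhere, this forces $v=u$.
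\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:general}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
We apply Proposition~\ref{prop:trace} to \eqref{eq:approx} for large $\ell$. Put
\[
 p=\varphi_\ell^++v_\ell-2,\qquad q=\varphi_\ell^-+u_\ell-2\le0,\qquad
 \xi=2B_0\chi+\ddc q\ge0.
\]
The density in \eqref{eq:approx} is $e^{G_\ell+p-q}$. Hypothesis (1) holds uniformly in $\ell$, by Lemma~\ref{lem:C0} and $\Delta v_\ell\ge-C$.

Next set
\[
 \Psi=(1+\delta)\psi+\delta q-2.
\]
Fix $\delta>0$ so small that $\delta\theta+\delta(2B_0+1)\chi\le a\chi$. Then on $\Omega$,
\[
 \Theta_\ell+\ddc\Psi\ge(1+\delta)\theta_\psi-\delta\theta+\delta\xi-2\delta B_0\chi\ge\delta(\chi+\xi),
\]
which is hypothesis (2). Since $v_\ell\ge\psi-1$,
\[
 \rho=v_\ell-\Psi\ge1-\delta\psi-\delta q.
\]
Both $-\psi$ and $-q$ are nonnegative. Together with $\N(\Theta_\ell)\le Ce^{-2\psi/c}$, this gives hypothesis (3) with $B$ independent of $\ell$.

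Finally, $v_\ell\le C$ and $q\ge\varphi^-+\psi-2$, so $\rho\le C-(1+2\delta)\psi-\delta\varphi^-$. After enlarging $A$, Proposition~\ref{prop:trace} yields
\[
 0<\Theta_\ell+\ddc v_\ell\le Ce^{-A(\psi+\varphi^-)}\chi\qquad\text{on }\Omega.
\]
The right side is independent of $\ell$ and locally bounded on $U$. By Proposition~\ref{prop:convergence} we may pass to the limit, which gives \eqref{eq:general-bound}. In particular $\Delta u$ is locally bounded on $U$. The last assertion follows from Proposition~\ref{prop:local} and Schauder theory.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The density $e^{\lambda u+G}$ lies in $L^p$ for some $p>1$. For $\lambda\ge0$ it is bounded. For $\lambda<0$ it is integrable by \eqref{eq:main}, and we use Berndtsson's openness theorem \cite{Berndtsson}: if $w$ is psh and $e^{-w}$ is integrable near a point, then so is $e^{-pw}$ for some $p>1$.

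Choose $\psi$ as in \eqref{eq:psi} with $\Omega=\Amp[\theta]$, and put $\tilde u=u-\sup_Mu$. Proposition~\ref{prop:begz} gives $\tilde u\ge V_\theta-C_0\ge\psi-C_0$. Apply Theorem~\ref{thm:general} to $\tilde u$, with $G+\lambda\sup_Mu$ in place of $G$, and with
\[
 \varphi^+=\max\{\lambda,0\}\,\tilde u,\qquad\varphi^-=\max\{-\lambda,0\}\,\tilde u,\qquad U=\Omega.
\]
We obtain $\theta_u\le Ce^{-A\psi}\chi$ on $\Omega$. Hence $\Delta u$ is locally bounded and $u\in C^1(\Omega)$. It follows that $\lambda u+G\in C^\alpha_{\rm loc}(\Omega)$, and so $u\in C^{2,\alpha}_{\rm loc}(\Omega)$. If $G$ is smooth, repeating this step gives $u\in C^\infty(\Omega)$.

The upper bound for $\theta_u$ and the inequality $\theta_u^n\ge C^{-1}e^{|\lambda|\psi}\chi^n$ give $\theta_u\ge C^{-1}e^{A'\psi}\chi$ for some $A'$. Now \eqref{eq:target} follows from \eqref{eq:psi}. When $\lambda=0$, the constant $C_0$ depends only on $M,\chi,\theta$ and $\|G\|_\infty$. The constants in Theorem~\ref{thm:general} and Proposition~\ref{prop:local} then have the asserted dependence.
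\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:calabi}]
Write $R=\Ric(\chi)-\ddc G$, with $G$ smooth and $\int_Me^G\chi^n=\vol[\theta]$. Proposition~\ref{prop:begz} gives a solution of \eqref{eq:main} with $\lambda=0$ and minimal singularities. By Theorem~\ref{thm:main}, $\theta_u$ is a smooth K\"ahler metric on $\Amp[\theta]$. Its volume form is $e^G\chi^n$, so its Ricci form is $R$.
\end{proof}

\section{Proof of Theorem \ref{thm:flow}}\label{sec:flow}
In this section $\theta_t=\chi-t\Ric(\chi)$, and a dot denotes $\partial_t$.

\begin{definition}\label{def:sub}
A \emph{subsolution on $[0,S]$} is a function $w$ on $(M\setminus Y)\times[0,S]$, where $Y$ is a proper analytic subset, which is continuous, bounded above, smooth for $t>0$, and satisfies
\[
 w(0)\le0,\qquad\theta_t+\ddc w>0,\qquad(\theta_t+\ddc w)^n\ge e^{\dot w}\chi^n\quad(t>0).
\]
\end{definition}

\begin{lemma}\label{lem:comparison}
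Let $f\ge0$ be smooth, and let $v\in C^\infty(M\times[0,S])$ solve
\begin{equation}\label{eq:flow}
 \omega=\theta_t+f\chi+\ddc v>0,\qquad\omega^n=e^{\dot v}\chi^n,\qquad v(0)=0.
\end{equation}
Then $w\le v$ for every subsolution $w$ on $[0,S]$.
\end{lemma}
\begin{proof}
By \cite[Lemma 2.1]{DP}, there is a quasi-psh function $y\le0$ which is smooth off $Y$ and tends to $-\infty$ at $Y$. After scaling it, we may assume $\ddc y\ge-\omega(t)$ for all $t\in[0,S]$. For $\eps>0$, the function $w+\eps y-v-2n\eps t$ attains its maximum. If this happens at a positive time, then $\theta_t+\ddc w\le(1+\eps)\omega$ there, so $\dot w\le\dot v+n\eps$. But at such a maximum $\dot w\ge\dot v+2n\eps$. Hence the maximum occurs at $t=0$ and is nonpositive. Let $\eps\to0$.
\end{proof}

Fix $0<S<T$. Choose $\psi$ satisfying \eqref{eq:psi} for the form $\theta_S$, with $\Omega=\Amp[\theta_S]$, and let $f_\ell$ be given by Lemma~\ref{lem:background} for $\theta_S$.

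Tosatti--Weinkove \cite[Theorem 1.2]{TW} proved that the Chern--Ricci flow $\partial_t\omega=-\Ric(\omega)$ starting at a Hermitian metric $\hat\omega$ exists smoothly up to the supremum of the times $t$ for which $\hat\omega-t\Ric(\hat\omega)+\ddc\phi>0$ for some smooth $\phi$. Take $\hat\omega=(1+f_\ell)\chi$. Its Chern--Ricci form differs from $\Ric(\chi)$ by a $\ddc$-exact form, so by Lemma~\ref{lem:background} this supremum exceeds $S$. The function
\[
 v_\ell(t)=\int_0^t\log\frac{\omega(s)^n}{\chi^n}\,ds
\]
then solves \eqref{eq:flow} with $f=f_\ell$.

\begin{proposition}[Uniform flow bounds]\label{prop:flow}
There are constants $A,C$, independent of $\ell$, such that on $\Omega\times[0,S]$
\[
 \frac tS\psi-Ct\le v_\ell\le Ct,\qquad C(\psi-1)\le\dot v_\ell\le C,\qquad
 \tr_\chi\omega\le Ce^{-A\psi}.
\]
\end{proposition}
\begin{proof}
Write $v=v_\ell$, $f=f_\ell$ and $D=\partial_t-L$. The bound $v\le Ct$ follows from the maximum principle, since $\theta_t+f\chi\le C\chi$. Moreover,
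\begin{equation}\label{eq:segment}
 \theta_t+\frac tS\ddc\psi=\Bigl(1-\frac tS\Bigr)\chi+\frac tS(\theta_S+\ddc\psi)\ge a\chi.
\end{equation}
So $t\psi/S+nt\log a$ is a subsolution, and Lemma~\ref{lem:comparison} gives the lower bound for $v$.

Choose $S'>S$ with $\theta_{S'}+\ddc\psi>0$ on $\Omega$. We have $D\dot v=-\tr_\omega\Ric(\chi)$ and $Dv=\dot v-n+\tr_\omega(\theta_t+f\chi)$. Therefore
\begin{align*}
 D(t\dot v-v-nt)&=-(1+f)\F<0,\\
 D\bigl((S'-t)\dot v+v-\psi+nt\bigr)&=\tr_\omega(\theta_{S'}+f\chi+\ddc\psi)>0.
\end{align*}
The first quantity vanishes at $t=0$, so $t\dot v\le v+nt\le Ct$. The second tends to $+\infty$ at $Z$, and it is nonnegative at $t=0$ because $\dot v(0)=n\log(1+f)$. Hence $(S'-t)\dot v\ge\psi-C$. This proves both bounds for $\dot v$.

For the trace, put $\Psi=(t/S+\delta)\psi$. By \eqref{eq:segment}, for a small fixed $\delta>0$ we have $\theta_t+f\chi+\ddc\Psi\ge a\chi/2$. Set $\rho=v-\Psi+C'$, with $C'$ so large that $\rho\ge1-\delta\psi$. Since $\psi\le0$,
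\begin{equation}\label{eq:Drho}
 D\rho\ge\dot v-n+\tfrac a2\F.
\end{equation}
By Lemma~\ref{lem:background} we can choose $A$, independent of $\ell$, with
\[
 \N(\theta_t+f\chi)^2\le e^{A\rho},\qquad Aa/2\ge C_1+1.
\]
Let $\sigma=A\rho$. The function $Q=\log\tau-\Phi(\sigma)$ attains its maximum on $\Omega\times[0,S]$, and it is bounded above at $t=0$. Suppose that the maximum is at least $1$ and occurs at a positive time. At that point $\partial_tQ\ge0$ and $\tau\ge1$, so
\[
 \Phi'(\sigma)\dot\sigma\le\frac{\dot\tau}{\tau}\le\frac{\Delta\dot v}{\tau}+C.
\]
Subtract \eqref{eq:max} with $H=\dot v$, and use $\Phi'\ge1$. This gives $D\sigma\le C_1\F+C$. By \eqref{eq:Drho} and \eqref{eq:algebra},
\[
 \F\le C-A\dot v\le C+An\log\F.
\]
Thus $\F\le C$ and $\tau\le e^{\dot v}\F^{n-1}\le C$ at that point. In every case $Q\le C$. Since $\rho\le C-(1+\delta)\psi$, the trace bound follows after enlarging $A$.
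\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
On each relatively compact open subset of $\Omega$, $f_\ell$ vanishes for large $\ell$. There the approximating metrics solve the K\"ahler--Ricci flow, and by Proposition~\ref{prop:flow} they are uniformly equivalent to $\chi$. Such solutions satisfy uniform interior bounds of all orders at positive times \cite{SW}. So a subsequence of $v_\ell$ converges, smoothly on compact subsets of $\Omega\times(0,S]$, to a solution $u^S$ of
\[
 \theta_t+\ddc u^S>0,\qquad(\theta_t+\ddc u^S)^n=e^{\dot u^S}\chi^n.
\]
The bounds $t\psi/S-Ct\le u^S\le Ct$ show that $u^S$ is continuous at $t=0$, with initial value $0$. In particular it is a subsolution. Each $u^S(t)$ is bounded above, so it extends uniquely to a $\theta_t$-psh function on $M$.

By Lemma~\ref{lem:comparison}, $u^S$ dominates every subsolution on every interval $[0,S_1]$ with $S_1\le S$. Hence $u^S$ and $u^{S_1}$ dominate each other on $[0,S_1]$. The functions $u^S$ therefore define a single family $u(t)$, $0\le t<T$, which is the largest subsolution. If $[\theta_S]$ is K\"ahler, then $Z$ is empty, $f_\ell=0$, and $u^S$ is the classical solution. This also gives smoothness up to $t=0$. Applying $\ddc$ to the logarithm of the equation gives $\partial_t\omega=-\Ric(\omega)$.

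It remains to show that $u(S)$ has minimal singularities. Let $\phi$ be the solution of $\langle(\theta_S+\ddc\phi)^n\rangle=c_S\chi^n$ given by Proposition~\ref{prop:begz}, where $c_S=\vol[\theta_S]/\int_M\chi^n$. It is nonpositive and has minimal singularities. By Theorem~\ref{thm:main}, it is smooth on $\Amp[\theta_S]$. Concavity of $\log\det$ shows that
\[
 \frac tS\,\phi+t\log\min\{1,c_S\}
\]
is a subsolution on $[0,S]$. Hence $u(S)\ge\phi-C$, which completes the proof.
\end{proof}

\end{document}
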